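\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\df}[1]{\textbf{\textit{#1}}}

\newtheorem{defn}{Definition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{lemme}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\title{Infinitely many fillable contact structures on every fillable manifold of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

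\subsection{Motivation}
An energy level of a mechanical system often carries a contact structure and bounds a region of the phase space. How many contact structures with such a symplectic filling fit on one smooth manifold $\Sigma$? On $S^3$ there is only one, \cite{Eli}. We show that from dimension $5$ on there are either none or infinitely many. This holds within each formal homotopy class and for each of the usual notions of filling.

The first infinite families on spheres are due to Ustilovsky, \cite{Ust}. In his thesis \cite{Fau1}, Fauck considered any $\Sigma$ of dimension $2n-1\geq5$ with an exact filling $W$ such that $\pi_1(\Sigma)\to\pi_1(W)$ is injective and $c_1(TW)$ vanishes on $\pi_2(W)$. He proved that one of three things happens:
\begin{itemize}
\item[a)] all such fillings have infinite dimensional Rabinowitz-Floer homology in every degree outside $[-n+1,n]$;
\item[b)] some contact structure on $\Sigma$ has infinitely many exact fillings;
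\item[c)] $\Sigma$ carries infinitely many exactly fillable contact structures.
\end{itemize}
Later work established c) under further hypotheses. Lazarev, \cite[Thm.~1.9]{Laz}, proved it for Weinstein fillable manifolds with $c_1=0$. Fauck, \cite{Fau2}, proved it under a finiteness condition on the Reeb orbits of a given degree. Bowden, Gironella, Moreno and Zhou, \cite{BGMZ}, found infinitely many exactly but not Weinstein fillable structures on Weinstein fillable manifolds of dimension at least $7$ with torsion $c_1$.

These results rely on graded Floer or contact homology groups. For a general $\Sigma$ such groups have no integer grading, depend on the filling, and may be too large to register a change. We use a different invariant, which is finite for every fillable structure: the smallest rank of the intersection form of a filling.

\subsection{Preliminaries}
Throughout, $n\geq3$ and $(\Sigma,\xi=\ker\alpha)$ is a closed cooriented contact manifold of dimension $2n-1$. Let $(W,\omega)$ be a compact symplectic manifold with oriented boundary $\Sigma$. Following \cite{MNW}, it is a \df{weak filling} if $\alpha\wedge(\omega+t\,d\alpha)^{n-1}>0$ on $\Sigma$ for all $t\geq0$. It is \df{strong} if $\omega|_{T\Sigma}=d\alpha$ for some choice of $\alpha$, and \df{exact} if this $\alpha$ extends to a primitive of $\omega$. For Weinstein fillings, which are exact, we refer to \cite{CE}.

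A Weinstein cobordism is \df{flexible} if it is built by attaching handles of index less than $n$ and then $n$-handles along a loose Legendrian link. Its negative end may be empty. By \cite[Ch.~13, 14]{CE}, this agrees with the usual definition up to Weinstein homotopy.

For a compact oriented $2n$-manifold $M$ and a field $\Bbbk$, let $r(M;\Bbbk)$ be the rank of the intersection form on the total homology $H_*(M;\Bbbk)$. Homology classes need not be homogeneous, and classes of non-complementary degrees have intersection number zero.

We write points of $\C^n=\C^{n-2}\times\C\times\C$ as
\[x=(q+ip,z,w)=(b,w),\qquad q,p\in\R^{n-2},\qquad b=(q+ip,z)\in\C^{n-1}.\]
Let $\alpha_0$ be the restriction of the radial Liouville form to the unit sphere, and put
\[N:=\big\{x\in S^{2n-1}\;\big|\;|(q,z)|\leq20\,|(p,w)|\big\},\qquad B:=\big\{x\in S^{2n-1}\;\big|\;q=0,\ z=0\big\}.\]
Thus $N\cong B\times D^n$ is a large tubular neighborhood of the unknotted sphere $B\cong S^{n-1}$. We orient $B$ as the boundary of the unit ball in $(p,w)$-space.

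\begin{defn}
A \textbf{tube} in $(\Sigma,\xi)$ is the image of a coorientation preserving contact embedding of $(N,\ker\alpha_0)$. Its \textbf{core} is the image of $B$.
\end{defn}

\subsection{Outline and main result}
In Section \ref{seccomp}, we attach a cap to a filling along each of several disjoint tubes and show that holomorphic spheres of small area stay in a compact set. In Section \ref{sectrans}, we prove that these spheres sweep out chains which bound the cores and have intersection number zero with each other. Section \ref{secsur} turns linking of cores into intersection numbers in the filling, and finds tubes around the belt spheres of flexible handles. Section \ref{secexotic} then proves the following.

\begin{theo*}[Main Theorem]
For every $n\geq3$ there is a contact structure $\zeta$ on $S^{2n-1}$ with the following property. Let $(\Sigma,\xi)$ be any closed connected weakly fillable contact manifold of dimension $2n-1$. Then the contact structures
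\[\xi_g:=\xi\,\#\,g\zeta=\xi\,\#\,\zeta\,\#\cdots\#\,\zeta,\qquad g=0,1,2,\dots\]
on $\Sigma$ are pairwise non-contactomorphic and lie in the formal homotopy class of $\xi$. If $\xi$ is weakly, strongly, exactly or Weinstein fillable, then so is every $\xi_g$.
\end{theo*}

In particular, Fauck's alternative c) always holds, with no condition on $\pi_1$, on $c_1$ or on the Reeb dynamics. The example of $S^3$ shows that the bound on the dimension is sharp. The structures are distinguished by the mechanism behind our second result.

\begin{theo*}[Rank Theorem]
Let $C$ be a flexible Weinstein cobordism with positive end $(\Sigma,\xi)$ and let $(W,\omega)$ be any weak filling of $(\Sigma,\xi)$. If $n=3$, assume that $\omega$ integrates to zero over the belt spheres of the $3$-handles, which is automatic for strong fillings. Then
\[r(W;\Q)\geq r(C;\Q).\]
If $W$ is exact, then also $r(W;\Z_2)\geq r(C;\Z_2)$.
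\end{theo*}

The $\Z_2$-statement needs only classical transversality and gluing, and it suffices for the Main Theorem when $\xi$ is exactly or Weinstein fillable. For general strong and weak fillings we use the virtual class of closed symplectic manifolds, as quoted in \ref{secvirt}.

The closest predecessor of the Rank Theorem is due to Zhou, \cite{Zho}, and independently to Eliashberg, Ganatra and Lazarev (see the account in \cite{Zho}). It determines the intersection form of exact fillings with torsion $c_1$ of a flexibly \emph{fillable} manifold, and Zhou removes the condition on the filling in some cases. Homological restrictions on strong fillings that survive connected sums appear in \cite{BGMZ}. Belt spheres of \emph{subcritical} handles were studied by Ghiggini, Niederkr\"uger and Wendl, \cite{GNW}, and fillings of surgeries on stabilized knots in dimension $3$ by Christian and Menke, \cite{CM}. Our caps are a local version of the one in the Eliashberg-Floer-McDuff theorem, \cite{McD}. The vanishing of intersection numbers comes from the cross-ratio argument for the associativity of quantum cohomology, \cite{RT,MS}.

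\section{Compactness}\label{seccomp}
In this section and the next, $(W,\omega)$ is a weak filling of $(\Sigma,\xi)$ and $N_1,\dots,N_k\subset\Sigma$ are disjoint tubes with cores $B_i$. We assume:
\begin{equation}
\textit{the class $[\omega]$ vanishes on every $N_i$.}\tag{E}
\end{equation}
This is automatic if $n\geq4$, if $W$ is strong, or if the cores are null-homologous in $\Sigma$.

\subsection{Capping the tubes}\label{seccap}
Choose a contact form $\alpha$ which equals $\alpha_0$ on the tubes. By (E), there is a closed $2$-form $\sigma$ on $\Sigma$ which is cohomologous to $\omega|_{T\Sigma}$ and vanishes on the tubes. We use the following fact.

\begin{lemme}[Massot, Niederkr\"uger \& Wendl, {\cite[Lem.~2.10]{MNW}}]\label{lemMNW}
For any contact form $\alpha$ and any closed $\sigma$ cohomologous to $\omega|_{T\Sigma}$, the form $\omega$ extends symplectically to $\widehat W=W\cup([0,\infty)\times\Sigma)$ so that $\omega=\sigma+d(t\alpha)$ for large $t$ and every level $\{t\}\times\Sigma$ is weakly filled.
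\end{lemme}

If $W$ is exact, we take $\sigma=0$ and the usual completion. Put $t=\kappa\rho$ and divide $\omega$ by a large constant $\kappa$. Then $\omega=\sigma/\kappa+d(\rho\alpha)$ on $\{\rho\geq1/10\}$. We extend $\rho$ by the constant $1/10$ over the rest of $\widehat W$.

The map $(\rho,y)\mapsto\sqrt\rho\,y$ identifies $[1/10,\infty)\times N_i$ symplectically with
\begin{equation}\label{eqcone}
\big\{x\in\C^n\;\big|\;|x|^2\geq1/10,\ |(q,z)|\leq20\,|(p,w)|\big\},\qquad\rho=|x|^2.
\end{equation}
On $\{\rho\geq1/10\}$, choose an almost complex structure $J$ which maps $4\rho\partial_\rho$ to the Reeb field and restricts to a fixed $d\alpha$-compatible structure on $\xi$. We can arrange that $J$ is the standard structure on the sets (\ref{eqcone}). As $-d\rho\circ J=4\rho\alpha$, the function $\rho$ is strictly plurisubharmonic there. For $\kappa$ large, $\omega$ tames $J$, and we extend $J$ to a tame structure on $\widehat W$.

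Let $U:=\{\rho<100\}\subset\widehat W$ and
\[O:=\big\{x\in\C^n\;\big|\;|x|<10,\ \max(|p|,|w|)>1/2\big\}.\]
The closure of $O$ in the ball $\{|x|<10\}$ lies in the interior of (\ref{eqcone}). So we get copies $O_1,\dots,O_k\subset U$ whose closures in $U$ are disjoint.

Give the Riemann sphere $S=\C\cup\{\infty\}$ a rotation invariant area form of total area $4$ which is standard on $\{|w|\leq1\}$. Consider, with the product K\"ahler structure,
\[E:=\big\{(b,w)\in\C^{n-1}\times S\;\big|\;|b|^2+\min(|w|^2,1)<100,\ \max(|p|,|w|)>1/2\big\}.\]
For each $i$, remove $O_i\cap\{|w|\geq1\}$ from $U$ and glue in a copy $E_i$ of $E$ along $O\cap\{|w|<1\}=E\cap\{|w|<1\}$. The result is an open symplectic manifold $X$ with a tame $J$. By construction,
\begin{equation}\label{eqclosed}
E_i\cap\{\max(|p|,|w|)\geq c\}\quad\text{is closed in $X$ for every }c>1/2.
\end{equation}
We call the sets $E_i\cap\{|w|>1\}$ the \df{caps}. Their complement is a subset of $U$, so $\rho$ is defined on it. The spheres $\{b\}\times S\subset E_i$ are called \df{fibers}. By (\ref{eqclosed}), the following submanifolds of $E_i$ are closed subsets of $X$:
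\[D_i:=\{w=\infty\},\qquad D_i':=\{w=2\},\qquad F_i:=\{w=\infty,\ q=0,\ z=0\}.\]
Here $D_i$ and $D_i'$ are complex hypersurfaces, and $F_i$ is an open $(n-2)$-disc with coordinate $p$.

Finally, we single out a compact copy of $W$ in $X$, together with some faces of it:
\begin{align*}
W'&:=\{\rho\leq81\}\setminus\textstyle\bigcup_i\big(O_i\cap\{|p|>4\text{ or }|w|>1\}\big),\\
\Phi_i&:=W'\cap O_i\cap\{\max(|p|/4,|w|)=1\}.
\end{align*}
In $\widehat W$, the set $W'$ is the region below the graph of a continuous function on $\Sigma$. This function is $\min(81,16/|p|^2,1/|w|^2)$ on the tubes and $81$ elsewhere. Sliding in the $\rho$-direction thus gives a homeomorphism $W'\cong W$ which takes $\Phi_i$ into $N_i$. The boundary of $W'$ lies in $\{\rho=81\}\cup\bigcup\Phi_i$. We write $\Omega$ for its interior.

\subsection{A priori estimates}
The manifold $X$ is not convex at infinity, so compactness needs an argument. We only use that $J$ is tame, that it is the product structure on the $E_i$, and that $\rho$ is strictly plurisubharmonic on $\{\rho>26\}$ outside the caps.

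\begin{lemme}\label{lemconf}
Let $u$ be a non-constant connected closed nodal $J$-curve in $X$ of area at most $8$.
\begin{itemize}
\item[a)] If $u$ meets $E_i\cap\{|p|\geq3\}$, then its image is a fiber in $E_i$.
\item[b)] We have $u\cdot D_i\geq0$. If $u\cdot D_i=0$, then $u$ misses $E_i\cap\{|w|>1/2\}$. If $u\cdot D_i=1$, then the non-constant components of $u$ meet this set in a single, simply covered graph $b=h(w)$ over $\{1/2<|w|\leq\infty\}$, and $|h(w)-h(\infty)|<1$ for $|w|\geq1$.
\item[c)] Suppose that $u\cdot D_i\leq1$ for all $i$ and that $|b|\leq4$ at all intersections with the $D_i$. Then $u$ lies in the compact set $X_0\subset X$ given by $|b|\leq5$ in the caps and $\rho\leq26$ outside.
\end{itemize}
\end{lemme}
\begin{proof}
a) Let $u$ pass through $(b_0,w_0)$ with $|p_0|\geq3$. By (\ref{eqclosed}), $b\circ u$ is a proper holomorphic map from $u^{-1}(E_i\cap\{|b-b_0|<2\})$ to the ball of radius $2$ around $b_0$. If it were non-constant near a preimage of $b_0$, Lelong's monotonicity inequality would give $u$ area at least $4\pi>8$. So the preimage of $b_0$ is open and closed, and $b\circ u\equiv b_0$. The map $w\circ u$ is then non-constant, hence onto $S$.

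b) By (\ref{eqclosed}), $w\circ u$ is a proper holomorphic map from $u^{-1}(E_i\cap\{|w|>1/2\})$ to the disc $\{1/2<|w|\leq\infty\}$. Its degree is $u\cdot D_i$. A component on which $w\circ u$ is constant is a compact curve in $\C^{n-1}$, so $u$ is constant on it. This gives all claims but the estimate.

Write $h=\sum_mh_my^m$ in the coordinate $y=1/(2w)$ on the unit disc. The area of $h$ is $\pi\sum m|h_m|^2\leq8$. For $|y|\leq1/2$, the Cauchy-Schwarz inequality gives
\[|h-h_0|^2\leq\frac8\pi\sum_{m\geq1}\frac{4^{-m}}m\leq\frac8{3\pi}<1.\]

c) By b), we have $|b|\leq5$ on the part of $u$ in the closed caps. Hence $\rho=|b|^2+1\leq26$ where $u$ crosses their boundary $\{|w|=1\}$. If $\rho\circ u$ exceeded $26$ outside the caps, it would have an interior local maximum on a non-constant component. This contradicts strict plurisubharmonicity.
\end{proof}

\subsection{Two moduli spaces}
All stable maps have genus zero. Let $\cP_i$ be the space of stable maps $(u,x_1,x_2,x_3)$ to $X$ of area at most $8$ with
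\[u\cdot D_l=\delta_{il}\ \ \forall\,l,\qquad u(x_1)\in F_i,\qquad u(x_2)\in D_i',\qquad ev(u):=u(x_3)\in W'.\]
For $i\neq j$, let $\cQ_{ij}$ be the space of stable maps $(u,x_1,\dots,x_4)$ of area at most $8$ with
\[u\cdot D_l=\delta_{il}+\delta_{jl}\ \ \forall\,l,\qquad\big(u(x_1),u(x_2),u(x_3),u(x_4)\big)\in F_i\times D_i'\times F_j\times D_j'.\]
In both spaces the marked points have pairwise distinct images. Let $\tau:\cQ_{ij}\to\Mbar_{0,4}\cong\C P^1$ be the cross-ratio of the stabilized domain.

\begin{prop}\label{propmod}
The spaces $\cP_i$ and $\cQ_{ij}$ are compact, and all their curves lie in $X_0$. Moreover:
\begin{itemize}
\item[i.] $ev(\cP_i)\cap\partial W'\subset\Phi_i$.
\item[ii.] The curves in $\cP_i$ with $ev(u)\in O_i\cap\{|p|\geq3\}$ are simply covered fibers with smooth domain, and $ev$ maps them bijectively onto $\{q=z=0,\ 3\leq|p|\leq4,\ |w|\leq1\}$.
\item[iii.] If a node of $u\in\cQ_{ij}$ separates $x_1,x_2$ from $x_3,x_4$, then cutting at this node gives a pair $(u_1,u_2)\in\cP_i\times\cP_j$ with $ev(u_1)=ev(u_2)\in\Omega$.
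\item[iv.] No curve in $\cQ_{ij}$ has a marked point on a constant component, and $\tau$ is not surjective.
\end{itemize}
\end{prop}
\begin{proof}
If $u\in\cP_i$ has $|p|\geq3$ at $x_1$, then it is a fiber by Lemma \ref{lemconf}\,a), and $|p|\leq4$ because it meets $W'$. A curve in $\cQ_{ij}$ is not a fiber, so it has $|p|<3$ at $x_1$ and $x_3$. In both cases Lemma \ref{lemconf}\,c) applies, and Gromov's theorem gives compactness.

i. We have $\rho(ev(u))\leq26$. By Lemma \ref{lemconf}\,a) and b), $u$ misses $\Phi_l$ for $l\neq i$.

ii. Such a curve has a fiber as its image and covers it once. Its marked points have distinct images, so stability excludes constant components. Conversely, each point of the given set determines exactly one such marked fiber.

iii. Each half has two marked points with distinct images and is thus non-constant. The first meets $D_i$ and the second meets $D_j$, which forces $u_1\cdot D_l=\delta_{il}$ and $u_2\cdot D_l=\delta_{jl}$. The image of the node lies on both halves. By Lemma \ref{lemconf}, it avoids every set $E_l\cap\{|p|\geq3\text{ or }|w|>1/2\}$ and has $\rho\leq26$. So it lies in $\Omega$.

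iv. Consider a maximal tree of constant components which is mapped to $E_i\cap\{|w|>1/2\}$. By Lemma \ref{lemconf}\,b), it is attached to the rest of the curve at one point only. It carries at most one marked point, which contradicts stability. The same holds for $j$.

Hence $x_1$ and $x_2$ both lie on the graph from Lemma \ref{lemconf}\,b), so they lie on the same component. Therefore $\tau$ misses the two boundary points of $\Mbar_{0,4}$ at which $x_1$ and $x_2$ are separated.
\end{proof}

Put $\cP_i^\circ:=ev^{-1}(\Omega)$. By ii., we may regard
\[L_i:=\{q=z=0,\ 3<|p|<4,\ |w|<1\}\subset O_i\]
as an open subset of $\cP_i^\circ$. We orient it by the coordinates $(p,w)$.

\begin{lemme}\label{lemclass}
Every Borel-Moore homology class on $\cP_i^\circ$ pushes forward to a class $Z\in H_*(W,N_i)$. If its restriction to $L_i$ is $m$ times the fundamental class, then $\partial Z=m[B_i]\in H_*(N_i)$.
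\end{lemme}
\begin{proof}
By compactness and Proposition \ref{propmod}\,i., the map $ev:\cP_i^\circ\to W'\setminus\Phi_i$ is proper. We obtain a class in $H_*^{BM}(W'\setminus\Phi_i)=H_*(W',\Phi_i)$, and hence in $H_*(W,N_i)$. Its boundary lies in the reduced homology of $N_i\simeq S^{n-1}$, so it is a multiple of $[B_i]$.

The retraction $N_i\to B_i$ corresponds to the map $(p,w)$ from $\Phi_i$ to the sphere $\{\max(|p|/4,|w|)=1\}$. So the multiple is the degree of this map on the boundary class, and we may compute it over $\{|p|=4,\ |w|<1\}$. In a neighborhood of this part of $\Phi_i$, our class is $m[L_i]$. The degree is therefore $m$.
\end{proof}

\section{Transversality and intersection numbers}\label{sectrans}
As the tubes are disjoint, there is an intersection pairing $H_*(W,N_i;\Bbbk)\times H_*(W,N_j;\Bbbk)\to\Bbbk$ for $i\neq j$. The aim of this section is the following theorem.

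\begin{theo}[Disjointness Theorem]\label{theodisj}~
\begin{itemize}
\item[a)] If $W$ is exact, there are classes $Z_i\in H_*(W,N_i;\Z_2)$ with $\partial Z_i=[B_i]$ and $Z_i\cdot Z_j=0$ for $i\neq j$.
\item[b)] For any weak filling satisfying \emph{(E)}, there are classes $Z_{i,e}\in H_*(W,N_i;\Q)$ for $e\in(0,8]$, all but finitely many zero, with $\partial Z_{i,4}=[B_i]$, $\partial Z_{i,e}=0$ for $e\neq4$, and
\begin{equation}\label{eqsum}
\sum_{e_1+e_2=e}Z_{i,e_1}\cdot Z_{j,e_2}=0\qquad\text{for }i\neq j\text{ and }e\leq8.
\end{equation}
\end{itemize}
\end{theo}

\subsection{Exact fillings}
We need the gluing theorem in the following form (see \cite[Ch.~10]{MS} and \cite[App.~B]{Par}). Consider a stable map made of two regular spheres joined at a node. Suppose that each sphere has two marked points which are transversally constrained to submanifolds, and that the evaluation maps at the node of the two constrained moduli spaces are transverse and of complementary dimensions. Then $\tau$ maps a neighborhood of this curve in the constrained space of stable maps bijectively onto a neighborhood of the corresponding boundary point of $\Mbar_{0,4}$.

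\begin{proof}[Proof of Theorem \ref{theodisj}\,a)]~\\
\underline{Step 1}: \textit{There is no bubbling.}\smallskip\\
The Liouville form extends over the caps to a primitive of $\omega$ on $X\setminus\bigcup D_l$. By Stokes' theorem, a closed $J$-curve has area $4\sum_lu\cdot D_l$. So every non-constant component meets some $D_l$.

A curve in $\cP_i$ thus has one non-constant component, and by stability no other. A curve in $\cQ_{ij}$ has at most two non-constant components. By Proposition \ref{propmod}\,iv.\ and stability, it has no constant ones. It is therefore either smooth or a pair as in Proposition \ref{propmod}\,iii. All components are simple, since each has intersection number $1$ with some $D_l$.\medskip\\
\underline{Step 2}: \textit{Transversality.}\smallskip\\
We perturb $J$ on the relatively compact open set $G:=\{\rho<30\}\setminus\bigcup\overline{E_l}$. A $C^1$-small perturbation preserves the three properties used for Lemma \ref{lemconf}.

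A sphere in $X_0$ which misses $G$ lies in one $\overline{E_l}$. There $b$ is holomorphic, so the sphere is a fiber. Along a fiber we have $TX=\mathcal O(2)\oplus\mathcal O^{n-1}$. Hence fibers are regular and meet the constraints $F_l$ and $D_l'$ transversally. Two fibers in different $E_l$ are disjoint, so in every pair at least one sphere meets $G$.

The transversality theorems for simple curves and their evaluation maps, \cite[Ch.~3, 6]{MS}, now give the following for a generic perturbation. We write $c_1$ for the Chern number of a curve.
\begin{itemize}
\item $\cP_i^\circ$ is a manifold of local dimension $n+2c_1-4$.
\item The maps $ev:\cP_i^\circ\to\Omega$ and $ev:\cP_j^\circ\to\Omega$ are transverse.
\item The smooth curves in $\cQ_{ij}$ form a manifold of local dimension $2c_1-6$.
\end{itemize}
By compactness, only finitely many values of $c_1$ occur. Let $Z_i$ be the push-forward of the $\Z_2$-fundamental class of $\cP_i^\circ$, summed over all dimensions. Lemma \ref{lemclass} gives $\partial Z_i=[B_i]$.\medskip\\
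\underline{Step 3}: \textit{We have $Z_i\cdot Z_j=0$.}\smallskip\\
Let $\cQ\subset\cQ_{ij}$ be the compact part with $c_1=4$. Let $\tau_0\in\Mbar_{0,4}$ be the boundary point which separates $x_1,x_2$ from $x_3,x_4$. Components of $\cP_i^\circ$ and $\cP_j^\circ$ have complementary dimensions exactly when their Chern numbers add up to $4$. So $\cQ\cap\tau^{-1}(\tau_0)$ is finite, and its cardinality modulo $2$ is $Z_i\cdot Z_j$.

The rest of $\cQ$ is a surface, which $\tau$ maps properly to $\Mbar_{0,4}\setminus\{\tau_0\}\cong\C$. By Proposition \ref{propmod}\,iv., this map is not onto, so its degree modulo $2$ is zero. By compactness and the gluing theorem, a regular value close to $\tau_0$ has as many preimages in $\cQ$ as $\tau_0$ has. This number is therefore even.
\end{proof}

\subsection{Strong and weak fillings}\label{secvirt}
Let $Y$ be a closed symplectic manifold with a tame almost complex structure. Write $\Mbar_m(A)$ for the space of stable maps to $Y$ in the class $A$ with $m$ marked points. Its virtual class is a linear functional $\int_{\Mbar_m(A)}$ on rational \v Cech cohomology in degree $\dim Y+2c_1(A)+2m-6$. We use two of its standard properties.
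\begin{itemize}
\item[(V1)] On classes with compact support in an open set of regular embedded spheres, it is integration with respect to the canonical orientation.
\item[(V2)] For every cohomology class $\gamma$ on $\Mbar_4(A)$,
\[\int_{\Mbar_4(A)}\gamma\cup\tau^*[pt]=\sum_{A_1+A_2=A}\ \int_{\Mbar_3(A_1)\times\Mbar_3(A_2)}gl^*\gamma\cup(ev_3\times ev_3)^*[\Delta].\]
\end{itemize}
Here $[\Delta]$ is the Thom class of the diagonal of $Y\times Y$. Its pull-back is supported on the set of pairs with the same value at $x_3$. On this set, the map $gl$ joins the two curves at $x_3$.

For the construction by global Kuranishi charts, from which (V1) is immediate, see \cite{AMS,HS}. Property (V2) is the splitting axiom on the level of moduli spaces. See \cite[Sec.~7]{AMS}, the proof of \cite[Prop.~3.12]{Hir}, and the summary in \cite{Cai}.

Fix a relatively compact open set $X'\subset X$ which contains $X_0\cup W'$. In Corollary \ref{coropen} of the appendix, we deduce from the closed case that the spaces of stable maps to $X'$ have virtual classes. These are Borel-Moore classes, that is, functionals on compactly supported cohomology, and they satisfy (V1) and (V2).

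\begin{proof}[Proof of Theorem \ref{theodisj}\,b)]
Let $\Theta_i:=ev_1^*[F_i]\cup ev_2^*[D_i']$ be the product of the pulled back Thom classes. Consider the open set of $3$-pointed stable maps to $X'$ with area $e$, with $u\cdot D_l=\delta_{il}$ and with $u(x_3)\in\Omega$. Capping its virtual class with $\Theta_i$ gives a Borel-Moore class on the set where both constraints hold. For $e\leq8$, this set is the area $e$ part of $\cP_i^\circ$.

Let $Z_{i,e}$ be the push-forward of this class. As $\cP_i$ is compact, only finitely many $e$ occur. By Lemma \ref{lemconf}\,a), all stable maps near $L_i$ are fibers. They are regular and embedded, have area $4$, and meet the constraints transversally. With the appropriate coorientation of $F_i$, (V1) and Lemma \ref{lemclass} give the stated values of $\partial Z_{i,e}$.

Now fix $e\leq8$. The $4$-pointed stable maps to $X'$ with area $e$ and $u\cdot D_l=\delta_{il}+\delta_{jl}$ form an open and closed set. On it, consider
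\[\gamma:=ev_1^*[F_i]\cup ev_2^*[D_i']\cup ev_3^*[F_j]\cup ev_4^*[D_j'].\]
This class is supported in the compact set $\cQ_{ij}$. By Proposition \ref{propmod}\,iv., we can choose the point in (V2) outside $\tau(\cQ_{ij})$. So the left hand side of (V2) vanishes.

On the right hand side, $gl^*\gamma$ is the restriction of $\Theta_i\times\Theta_j$. By Proposition \ref{propmod}\,iii., the integrand is supported on the compact set of pairs in $\cP_i^\circ\times\cP_j^\circ$ with the same evaluation and total area $e$. By the projection formula for $ev\times ev$, the right hand side equals
\[\sum_{e_1+e_2=e}\pm\big\langle[\Delta],Z_{i,e_1}\times Z_{j,e_2}\big\rangle=\pm\sum_{e_1+e_2=e}Z_{i,e_1}\cdot Z_{j,e_2}.\]
The sign depends only on $n$, because all virtual dimensions are even. This proves (\ref{eqsum}).
\end{proof}

\section{Contact surgery and linking numbers}\label{secsur}

\subsection{From linking to intersection}
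Let $\cN,\cN'\subset\Sigma$ be disjoint unions of tubes, disjoint from each other. Let $K\subset H_{n-1}(\cN;\Bbbk)$ and $K'\subset H_{n-1}(\cN';\Bbbk)$ consist of the classes which vanish in $\Sigma$. For $a\in K$ and $a'\in K'$, the \df{linking number} $\lk(a,a')$ is the intersection number of $a'$ with a chain in $\Sigma$ bounded by $a$. Its sign convention is fixed by the next lemma. We write $\ell(\cN,\cN';\Bbbk)$ for the rank of this pairing.

\begin{lemme}\label{lemlink}
Let $M$ be a compact oriented $2n$-manifold such that $\Sigma$ is a union of components of its oriented boundary. Let $Z\in H_*(M,\cN)$ and $Z'\in H_*(M,\cN')$ have boundaries $a\in K$ and $a'\in K'$. Then their images in $H_*(M,\Sigma)$ lift to classes $\widehat Z,\widehat Z'\in H_*(M)$, and all such lifts satisfy
\[\widehat Z\cdot\widehat Z'=Z\cdot Z'+\lk(a,a').\]
\end{lemme}
\begin{proof}
Represent the classes by chains and choose $c,c'$ in $\Sigma$ with $\partial c=a$ and $\partial c'=a'$. Attach a collar $[0,2]\times\Sigma$ to $M$. Close up $Z$ with $[0,1]\times a$ and $\{1\}\times c$, and close up $Z'$ with $[0,2]\times a'$ and $\{2\}\times c'$. The only new intersections are those of $\{1\}\times c$ with $[0,2]\times a'$, which give the linking number. Two lifts differ by a class from $\Sigma$, and such a class has zero intersection with all of $H_*(M)$.
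\end{proof}

\begin{prop}\label{proprank}
Every weak filling $W$ which satisfies \emph{(E)} for the tubes of $\cN\cup\cN'$ has $r(W;\Q)\geq\ell(\cN,\cN';\Q)$. If $W$ is exact, then $r(W;\Z_2)\geq\ell(\cN,\cN';\Z_2)$.
\end{prop}
\begin{proof}
Apply Theorem \ref{theodisj} to all tubes of $\cN\cup\cN'$. In the exact case, put $Z(a):=\sum a_iZ_i$ for $a=\sum a_i[B_i]$ in $K$ or $K'$. Lemma \ref{lemlink} gives $\widehat Z(a)\cdot\widehat Z(a')=\lk(a,a')$, and the claim follows.

In general, take a formal variable $T$ with real exponents and put $Z(a):=\sum_{i,e}a_iZ_{i,e}T^{e-4}$. Only the coefficient of $T^0$ has a boundary, and this boundary is $a$. Lift each coefficient to $H_*(W;\Q)$. By Lemma \ref{lemlink} and (\ref{eqsum}),
\[\widehat Z(a)\cdot\widehat Z(a')=\lk(a,a')+\text{positive powers of }T.\]
So every non-zero minor of $\lk$ is the constant term of the corresponding minor of these intersection numbers. The intersection form of $W$ thus has rank at least $\ell(\cN,\cN';\Q)$ over the fraction field of $\Q[T^{\R}]$. Extending the field does not change the rank.
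\end{proof}

\subsection{Tubes around belt spheres}
We use Murphy's h-principle, \cite{Mur}, see also \cite[Ch.~7]{CE}. It holds in any contact manifold of dimension at least $5$, compact or not. It says that every formal Legendrian link is formally isotopic to a loose Legendrian link, and that formally isotopic loose links are Legendrian isotopic. Here a link is loose if each component is loose in the complement of the others.

\begin{lemme}\label{lemloose}
Let $\Lambda=\Lambda_1\cup\dots\cup\Lambda_k$ be a loose Legendrian link in a contact manifold $\Sigma_-$ of dimension $2n-1$. Then $\Sigma_-\setminus\Lambda$ contains disjoint tubes $N_1,\dots,N_k,N_1',\dots,N_k'$ whose cores bound disjoint embedded $n$-discs in $\Sigma_-$. The discs of $N_i$ and $N_i'$ each meet $\Lambda$ transversally in a single point, which lies on $\Lambda_i$.
\end{lemme}
\begin{proof}
The standard sphere minus a point is the standard $\R^{2n-1}$, and every compact subset of it embeds into any Darboux ball. So every Darboux ball contains a tube together with an embedded disc bounded by its core. Choose $2k$ such configurations in disjoint balls, two in the component of each $\Lambda_i$. Let $\Sigma_-'$ be the open complement of the tubes.

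Take two small normal $n$-discs to each $\Lambda_i$, all disjoint. By the disc theorem, a smooth ambient isotopy moves them to the $2k$ chosen discs. The image of $\Lambda$ then misses the cores. A further isotopy, radial around the cores and fixing them, pushes it into $\Sigma_-'$. We carry the formal Legendrian structure of $\Lambda$ along these isotopies.

By the existence part of the h-principle \emph{in $\Sigma_-'$}, the resulting link is formally isotopic in $\Sigma_-'$ to a loose Legendrian link $\Lambda'$. This last isotopy extends to an ambient one which fixes the tubes. So the lemma holds for $\Lambda'$, with the images of the normal discs.

The links $\Lambda$ and $\Lambda'$ are loose and formally isotopic in $\Sigma_-$, hence Legendrian isotopic. A contact isotopy which takes $\Lambda'$ to $\Lambda$ transports the tubes and the discs.
\end{proof}

\begin{prop}\label{propflex}
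The positive end $\Sigma$ of a flexible Weinstein cobordism $C$ contains disjoint unions of tubes $\cN,\cN'$, disjoint from each other, whose cores are isotopic to belt spheres of $n$-handles and which satisfy $\ell(\cN,\cN';\Bbbk)\geq r(C;\Bbbk)$ for every field $\Bbbk$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lemloose} to the attaching link $\Lambda$ of the $n$-handles. The surgery can be done in an arbitrarily small neighborhood of $\Lambda$, so the tubes survive in $\Sigma$. Put $\cN=\bigcup N_i$ and $\cN'=\bigcup N_i'$.

In each disc of the lemma, replace the part near $\Lambda_i$ by a parallel copy of the cocore of the $i$-th handle. We obtain $2k$ disjoint discs in $C$. They define classes $Z_i\in H_n(C,N_i)$ and $Z_i'\in H_n(C,N_i')$ with $Z_i\cdot Z_j'=0$ for all $i,j$. With suitable orientations, $Z_i$ and $Z_i'$ both map to the class of the $i$-th cocore in $H_n(C,\Sigma)$.

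Seen from $\Sigma$, the cobordism has handles of index at least $n$ only. Hence the cocores span $H_n(C,\Sigma)$, and $H_d(C,\Sigma)=0$ for $d<n$. The latter shows that only $H_n(C)$ contributes to $r(C;\Bbbk)$. Any $y,y'\in H_n(C)$ are lifts of classes $Z=\sum a_iZ_i$ and $Z'=\sum a_i'Z_i'$, whose boundaries lie in $K$ and $K'$. Lemma \ref{lemlink} gives $y\cdot y'=\lk(\partial Z,\partial Z')$. Letting $y$ and $y'$ run through a basis proves the inequality.
\end{proof}

\begin{proof}[Proof of the Rank Theorem]
The tubes of Proposition \ref{propflex} satisfy (E), by the assumption on $\omega$ if $n=3$. Now apply Proposition \ref{proprank}.
\end{proof}

\section{Exotic contact structures and fillings}\label{secexotic}
We first choose the sphere. Lazarev's theorem \cite[Thm.~1.9]{Laz}, applied to the standard sphere, provides flexible Weinstein domains with infinitely many different cohomology groups whose boundary is $S^{2n-1}$ with a contact structure in the standard formal homotopy class. The reduced homology of such a domain is free and concentrated in degree $n$. Fix one of them, $V$, with $H_n(V;\Z)\neq0$, and let $\zeta$ be the contact structure on its boundary.

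\begin{theo}\label{theosum}
Let $(\Sigma,\eta)$ be any closed connected contact manifold of dimension $2n-1$. Every weak filling $W$ of $(\Sigma,\eta\,\#\,g\zeta)$ satisfies $r(W;\Q)\geq g$. If $W$ is exact, then $r(W;\Z_2)\geq g$.
\end{theo}
\begin{proof}
As $\partial V$ is a sphere, the intersection form on $H_n(V;\Z)$ is unimodular, so $r(V;\Z_2)\geq1$. By Proposition \ref{propflex}, $(S^{2n-1},\zeta)$ contains two disjoint tubes whose cores have odd linking number.

Form the connected sums away from these tubes. We obtain $g$ pairs of tubes in $(\Sigma,\eta\,\#\,g\zeta)$. Each core bounds a chain in its own summand. Hence (E) holds, and the $g\times g$ linking matrix is diagonal with odd entries. Now apply Proposition \ref{proprank}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We have $\Sigma\,\#\,S^{2n-1}\cong\Sigma$, and $\zeta$ is formally standard. So $\xi_g$ is a contact structure on $\Sigma$ in the formal homotopy class of $\xi$.

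Let $W$ be a filling of $\xi$. Joining $g$ copies of $V$ to $W$ by Weinstein $1$-handles gives a filling $W_g$ of $\xi_g$ of the same type as $W$. If $W$ is only weak, we first apply Lemma \ref{lemMNW} with a form $\sigma$ that vanishes near the attaching points.

Suppose that $\xi_j\cong\xi_{j+m}$ for some $m\geq1$. If the contactomorphism preserves the coorientation, then $\xi_j\cong\xi_j\,\#\,m\zeta$. Otherwise, write a bar for the opposite coorientation. Then $\bar\xi_j\cong\xi_j\,\#\,m\zeta$ and $\xi_j\cong\bar\xi_j\,\#\,m\bar\zeta$, so that $\xi_j\cong\xi_j\,\#\,m\bar\zeta\,\#\,m\zeta$.

In both cases, iterating shows that for every $g$ the structure $\xi_j$ has the form $\eta\,\#\,g\zeta$ for some $\eta$. By Theorem \ref{theosum}, the compact manifold $W_j$ has $r(W_j;\Bbbk)\geq g$ for all $g$, where $\Bbbk=\Z_2$ if $W$ is exact and $\Bbbk=\Q$ otherwise. This is impossible.
\end{proof}

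By Eliashberg's existence theorem, \cite[Thm.~13.1]{CE}, every almost Weinstein filling is realized by a Weinstein domain. So the condition $c_1=0$ can be dropped from Lazarev's result.

\begin{cor}
Every closed connected almost contact manifold of dimension at least $5$ with an almost Weinstein filling carries infinitely many pairwise non-contactomorphic Weinstein fillable contact structures in its formal homotopy class.
\end{cor}

\begin{rem}
Our method makes the topology of the fillings grow with $g$. It does not decide whether one can always find infinitely many contact structures with diffeomorphic fillings, nor whether Fauck's alternative b) always holds.
\end{rem}

\appendix
\section{Virtual classes for open targets}
The literature treats closed targets, so we reduce to that case.

\begin{lemme}\label{lememb}
Let $J$ be a tame almost complex structure on a symplectic manifold $(X^{2n},\omega)$ and let $X'\subset X$ be open and relatively compact. Then some closed symplectic manifold $Y$ with a tame almost complex structure contains $(X'\times\mathbb D,J\oplus i)$ as an open subset, where $\mathbb D\subset\C^m$ is a small ball.
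\end{lemme}
\begin{proof}
Let $X_1\subset X$ be a compact submanifold with boundary whose interior contains $\overline{X'}$. Perturbing and rescaling $\omega$, we obtain an integral symplectic form $\omega_1$ on $X_1$ which tames $J$. Choose an embedding $f_1$ of $X_1$ into a large complex Grassmannian $Gr$ such that the tautological bundle $\mathcal E$ pulls back to $(TX,J)$. Let $\omega_{Gr}$ be an integral K\"ahler form.

By Tischler's theorem, \cite{Tis}, every integral closed $2$-form on a closed manifold is a pull-back of the Fubini-Study form. The form $\omega_1-f_1^*\omega_{Gr}$ extends to an integral closed form on the double of $X_1$. It therefore equals $f_2^*\omega_{FS}$ for a map $f_2:X_1\to\C P^M$. So $(f_1,f_2)$ is a symplectic embedding of $(X_1,\omega_1)$ into $Y_0:=Gr\times\C P^M$.

Choose a complex vector bundle $\mathcal F$ on $Y_0$ with $TY_0\oplus\mathcal F\cong\mathcal E\oplus\C^m$ and $m\geq n$. Let $Y:=\mathbb P(\mathcal F\oplus\C)$. The curvature form of $\mathcal O(1)$ plus a large multiple of the form on $Y_0$ is symplectic on $Y$. The section $\mathbb P(\C)\cong Y_0$ has normal bundle $\mathcal F$ and inherits a multiple of its original form.

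The normal bundle $\nu$ of $X_1$ in $Y$ now satisfies $TX\oplus\nu\cong TX\oplus\C^m$. It is stably trivial of rank $m\geq n$, hence trivial. By the symplectic neighborhood theorem, a neighborhood of $\overline{X'}$ in $Y$ is a symplectic product. There $J\oplus i$ is tame. After shrinking $\mathbb D$, it extends from $X'\times\mathbb D$ to a tame structure on $Y$.
\end{proof}

\begin{cor}\label{coropen}
The spaces of stable maps to $(X',J)$ carry functionals on their compactly supported cohomology, in the expected degree, which satisfy \emph{(V1)} and \emph{(V2)} for compactly supported $\gamma$.
\end{cor}
\begin{proof}
A closed connected holomorphic curve in $X'\times\mathbb D$ has constant $\mathbb D$-coordinate. So the product of $\mathbb D$ with the space of stable maps to $X'$ is an open subset of the space of stable maps to $Y$. Let $\beta\in H_c^{2m}(\mathbb D)$ be the positive generator. Define the integral of $\gamma$ as the integral of $\gamma\times\beta$, extended by zero, against the virtual class for $Y$.

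A regular sphere in $X'$ stays regular in $X'\times\mathbb D$, which gives (V1). For (V2), apply the closed case to $\gamma\times\beta$. The Thom class of the diagonal of $X'\times\mathbb D$ is $[\Delta_{X'}]\times[\Delta_{\mathbb D}]$, and $\beta\cup[\Delta_{\mathbb D}]=\beta\times\beta$ in $H_c^{4m}(\mathbb D\times\mathbb D)$. So the formula for $Y$ becomes the formula for $X'$.
\end{proof}

\end{document}
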